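\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\Hol}{\operatorname{Hol}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title[Surfaces carrying Anosov diffeomorphisms]{The classification of surfaces carrying Anosov diffeomorphisms with dense periodic points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which orientable surfaces carry a diffeomorphism that has dense periodic points and is Anosov for a complete metric. They are the torus and the open surfaces with either no punctures or infinitely many. On each of these surfaces the diffeomorphism can be chosen smooth, topologically mixing, and uniform with respect to a metric of bounded geometry.
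\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The torus is the only closed surface that carries an Anosov diffeomorphism. On an open surface hyperbolicity depends on the metric and is by itself a weak condition: even a translation of the plane is Anosov for a suitable complete metric. It has been asked several times whether rigidity returns once the periodic points are required to be dense.

In this paper we show that almost none of it does. Ures and Yu \cite{UY} recently found one obstruction, namely that a puncture cannot be periodic. We prove that for orientable open surfaces there is no other, whatever the genus and the space of ends, even under the uniformity assumptions of Ben Ovadia and DeWitt \cite{BD}.

\subsection{Definition of Complete and Uniform Anosov Diffeomorphisms}
Surfaces are connected, second countable and, unless we say otherwise, without boundary. A \emph{puncture} is an isolated planar end.

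\begin{definition}
A diffeomorphism $f$ of a surface $S$ is \emph{complete Anosov} if there are a complete Riemannian metric, a continuous invariant splitting $TS=E^u\oplus E^s$ into uniquely integrable line fields, and $C,\chi>0$ such that
\[
\|df^{-n}|_{E^u}\|\le Ce^{-\chi n}\quad\text{and}\quad\|df^{n}|_{E^s}\|\le Ce^{-\chi n}\qquad\text{for all } n\ge0.
\]
It is \emph{uniform} if in addition the metric has bounded geometry, $f$ and $f^{-1}$ have bounded derivatives of every order, and the splitting is uniformly continuous with angle bounded below.
\end{definition}

A uniform diffeomorphism in this sense satisfies \cite[Definition~1.3]{BD}.

\subsection{Main Result}

\begin{thm}\label{thm:main}
For an orientable surface $S$ the following are equivalent.
\begin{enumerate}
\item $S$ carries a complete Anosov diffeomorphism with dense periodic points.
\item $S$ carries a $C^\infty$, topologically mixing, uniform Anosov diffeomorphism with dense periodic points.
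\item $S$ is the torus, or $S$ is open and has either no punctures or infinitely many.
\end{enumerate}
\end{thm}

Thus there are such diffeomorphisms on $\R^2\setminus\Z^2$, on the sphere minus a Cantor set, on the one-ended surface of infinite genus, and on uncountably many other surfaces. Our contribution is the implication $(3)\Rightarrow(2)$. The implication $(1)\Rightarrow(3)$ follows from the next theorem.

\begin{thm}[{\cite[Theorem~1.2]{UY}}]\label{thm:UY}
If $f$ is a complete Anosov diffeomorphism of an open surface and has dense periodic points, then no puncture is periodic under the action of $f$ on the space of ends.
\end{thm}

\subsection{Motivation}
Anosov diffeomorphisms of complete surfaces with dense periodic points arise in the work of Rodriguez Hertz, Rodriguez Hertz and Ures \cite{RRU} on non-accessible partially hyperbolic diffeomorphisms of $3$-manifolds, as the dynamics on the boundary leaves of a hypothetical invariant lamination. This led to \cite[Question~3.13]{CRRU}, which asks whether such a surface must be a torus when the invariant manifolds are complete, their angles are bounded, and those of periodic points are dense. Ben Ovadia and DeWitt \cite{BD} constructed Margulis measures in the uniform setting as a step toward an affirmative answer. Ures and Yu answered the question affirmatively for surfaces of finite type, and posed the general intrinsic version as \cite[Problem~1.1]{UY}.

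Theorem \ref{thm:main} gives a negative answer to both questions as they are posed, and lists the orientable surfaces on which they fail. We do not claim that our examples extend to partially hyperbolic diffeomorphisms of closed $3$-manifolds, and we do not treat non-orientable surfaces. Remark \ref{rem:margulis} describes the Margulis measures of the simplest example.

\subsection{Earlier Examples and Related Constructions}
The Anosov translation of the plane is due to White \cite{Wh}. Mendes \cite{Me} showed that an Anosov diffeomorphism of the plane has at most one non-wandering point. Barthelm\'e and Lu \cite{BL} obtained transitive Anosov flows on open $3$-manifolds by passing to infinite covers.

We also use covers, together with two classical tools. The first is Thurston's construction of affine maps from a pair of multicurves \cite{Th}. The second is Fried's transverse pair of pants \cite{Fr}. The surgery in Section \ref{sec:surgery} is a non-compact version of adding such a pair of pants to a global section, an operation used for toral automorphisms by Dehornoy and Shannon \cite{DS}. Mixing lifts of pseudo-Anosov maps isotopic to the identity were studied by Addas-Zanata and Jacoia \cite{AJ}. We need to control every singular orbit, so we build our map by hand.

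\subsection{Outline of the Proof}
A pseudo-Anosov map is Anosov away from its singularities, but the flat metric there is incomplete. This cannot be repaired at a periodic singularity. Our starting point is that it can be repaired at a singularity that escapes to infinity at linear speed. A point at distance $\lambda^{-\ell}$ from such a singularity follows it for $\ell$ steps, and then needs a further time proportional to $\ell$ to come back. The extra time lets us enlarge the metric by more than $\lambda^{\ell}$ without losing hyperbolicity.

In Section \ref{sec:model} we construct, on an arbitrary open orientable surface, a pseudo-Anosov map with dense periodic points such that each singularity arrives from an end and returns to the same end at linear speed. In Section \ref{sec:remove} we remove each singular orbit in one of three ways, according to the nature of its end. We delete the orbit, or delete an orbit of Cantor sets containing it, or replace it by a one-ended surface. This yields the prescribed topological type. In Section \ref{sec:metric} we construct a complete metric with uniform local product structure, and in Section \ref{sec:end} we smooth the result.

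\section{A Pseudo-Anosov Map with Drifting Singularities}\label{sec:model}

A \emph{flat surface} has an atlas with transition maps $z\mapsto\pm z+c$ away from a discrete set of cone points, which we call singular. Horizontal and vertical directions, and the sign of a slope, are then well defined. Straight segments have no singular points in their interiors.

\subsection{A Flat Torus}
In $\T^2=\R^2/\Z^2$ let $q_0=(0,0)$ and $p_0=(\frac12,0)$, and consider the segments
\[
I_0=[0,\tfrac12]\times\{0\},\quad J_0=[\tfrac12,1]\times\{0\},\quad
I_1=\{\tfrac14\}\times[\tfrac14,\tfrac34],\quad J_1=\{\tfrac14\}\times[-\tfrac14,\tfrac14].
\]
Let $\alpha_i$ and $\beta_i$ bound thin disc neighborhoods of $I_i$ and $J_i$. Each of the pairs $(\alpha_0,\beta_0)$, $(\alpha_0,\beta_1)$, $(\alpha_1,\beta_1)$ meets in four points, and there are no other intersections. The complementary regions are seven quadrilaterals, a $12$-gon containing $(\frac34,\frac12)$, and four bigons containing $q_0$, $p_0$ and $(\frac14,\pm\frac14)$.

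Following \cite{Th}, make the cell dual to each crossing of $\alpha_i$ and $\beta_j$ a rectangle of height $H_i$ and width $W_j$, where
\[
H_0=W_0=1,\qquad H_1=\tfrac14(1+\sqrt{33}),\qquad W_1=2+2H_1.
\]
This is a flat structure with a cone point of angle $\pi$ in each bigon and one of angle $6\pi$ in the $12$-gon. We place these at the five points just named. The horizontal cylinders around $\alpha_0,\alpha_1$ have circumferences $4+4W_1$ and $4W_1$. The vertical cylinders around $\beta_0,\beta_1$ have circumferences $4$ and $4+4H_1$.

Since $2H_1^2=H_1+4$, the shears
\[
\begin{pmatrix}1&2+2W_1\\0&1\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}1&0\\2&1\end{pmatrix}
\]
twist the cylinders of $\alpha_0$, respectively $\beta_0$, by half a turn, and those of $\alpha_1$, respectively $\beta_1$, by a full turn. The inner boundary of the cylinder of $\alpha_0$ or $\beta_0$ is a circle folded onto a segment from $q_0$ to $p_0$, and a half turn respects this folding. So the shears define affine homeomorphisms $A$ and $B$. Relative to the cone points, $A$ is the half twist along $I_0$ times the Dehn twist about $\alpha_1$, and $B^{-1}$ is the half twist along $J_0$ times the Dehn twist about $\beta_1$. All four twists have the same handedness.

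Regard $\T^2$ as an orbifold with a single point of order two at $q_0$. Let $P\cong\R^2$ be its universal cover, $\Gamma$ the deck group, and $\tau\colon\Gamma\to\Z^2$ the natural homomorphism. The flat structure lifts to $P$, and the lifts of $q_0$ are regular points. A \emph{horizontal line} will mean a component of the preimage in $P$ of the circle $\{y=\frac12\}\subset\R^2/\Z^2$. Its stabilizer is infinite cyclic, and $\tau$ is injective on it.

\begin{lemma}\label{lem:drift}
The map $B^{-1}A$ has a lift $G\colon P\to P$ that commutes with $\Gamma$ and has the following property. For every singular point $s\in P$ we have $G(s)=\gamma_s s$, where $\gamma_s\neq1$ stabilizes a horizontal line.
\end{lemma}

\begin{proof}
Perform the four twists one after another, each by an isotopy supported in its disc. The half twists move $q_0$ one unit to the right and $p_0$ one unit to the left. As they have the same handedness, $p_0$ passes $q_0$ on the same side both times. Each of the other three cone points moves only around loops in discs that do not contain $q_0$, which is stationary at those times.

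Compose the isotopy with translations of $\R^2/\Z^2$ so that $q_0$ stays fixed. In $\T^2\setminus\{q_0\}$, the track of $p_0$ is now freely homotopic to the circle $\{y=\frac12\}$ traversed twice, and the tracks of the other three points to this circle traversed once. Lift the isotopy to $P$, starting at the identity, and let $G$ be its endpoint.
\end{proof}

\subsection{The Map on the Universal Cover}
The cylinders of $\alpha_0,\beta_0$ lift to $P$ with degree two, and those of $\alpha_1,\beta_1$ with degree one. Hence $A^4$ lifts to an affine map $\wt A$ that fixes the boundary of each horizontal cylinder pointwise and twists the cylinder at least once. Define $\wt B$ from $B^4$ in the same way. Both maps commute with $\Gamma$ and fix all singular points. For a large integer $m$, set
\[
f=(\wt A^2\wt B^2)^m\,\wt A^2\,\wt B\,G .
\]
Then $f$ commutes with $\Gamma$, and $f^n(s)=\gamma_s^ns$ for all singular $s$. Its derivative is, up to sign, a product of positive powers of the two shears. It is therefore hyperbolic, with unstable direction of positive slope and stable direction of negative slope.

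A segment \emph{crosses} a cylinder if a subsegment runs through the cylinder from one boundary component to the other. It \emph{winds in} the cylinder if moreover this subsegment has positive slope and goes around at least twice. Fix $\rho>1$ larger than all the distances $d(s,\gamma_ss)$. These distances do not depend on $m$.

\begin{lemma}\label{lem:spread}
For $m$ large the following holds. If a segment $\sigma$ of positive slope crosses a horizontal cylinder $\mc C$ and $n\ge1$, then $f^n(\sigma)$ winds in every horizontal cylinder within distance $n\rho$ of $\mc C$.
\end{lemma}

\begin{proof}
By induction it suffices to treat $n=1$, and we may assume $\sigma\subset\mc C$. The map $\wt BG$ has the derivative of $B^3A$, so $\wt BG(\sigma)$ has positive slope and vertical extent at least $6(2+2W_1)>2H_1$. It thus crosses a horizontal cylinder $\mc C'$. This cylinder is at bounded distance from $\mc C$, because $\wt BG$ commutes with the cocompact group $\Gamma$. After applying $\wt A^2$, the segment winds in $\mc C'$.

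A segment that winds in a horizontal cylinder crosses every vertical cylinder sharing a rectangle with it, and its image under $\wt B^2$ winds in all of these. The same holds with the two directions exchanged. Any two cylinders are joined by a chain of cylinders sharing rectangles, and by cocompactness the length of the chain is bounded in terms of their distance. The lemma follows.
\end{proof}

Fix such an $m$. We record two consequences. The first is:
\begin{equation}\label{eq:follow}
\begin{gathered}
\text{every sequence $(y_n)_{n\in\Z}$ with $d(y_n,y_{n+1})\le1$ is followed}\\
\text{by an orbit of $f$ within a uniformly bounded distance.}
\end{gathered}
\end{equation}
Indeed, choose closed horizontal cylinders containing the $y_n$. Nested subsegments realize each finite part of this itinerary, and the cylinders are compact.

For the second, let $V\subset P$ be open and non-empty, and let $\gamma$ be $1$ or some $\gamma_s$. Then
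\begin{equation}\label{eq:mix}
f^n(V)\cap\gamma^nV\neq\varnothing\qquad\text{for all large }n.
\end{equation}
To see this, take $j$ such that $f^j(V)$ contains an unstable segment crossing a horizontal cylinder $\mc C_1$, and $f^{-j}(V)$ contains a stable segment crossing a horizontal cylinder $\mc C_2$. For large $n$ we have $d(\mc C_1,\gamma^n\mc C_2)\le(n-2j)\rho$, so a segment in $f^{n-j}(V)$ winds in $\gamma^n\mc C_2$. It meets every segment of negative slope that crosses this cylinder, and hence it meets $f^{-j}(\gamma^nV)$.

\subsection{Periodic Points and Horseshoes}
From now on $x$ and $y$ denote unstable and stable coordinates. We use the flat metric $dx^2+dy^2$, scaled to dominate the previous one.

Let $R$ be a small embedded rectangle with stable and unstable sides, containing no singular point except perhaps a corner. Apply \eqref{eq:mix} to the middle third $V$ of $R$. For large $n$ we get $z\in V$ with $z'=\gamma^{-n}f^n(z)\in V$. The unstable segment of $R$ through $z'$ pulls back to a short segment through $z$. So $\gamma^{-n}f^n$ maps a thin strip of full height around $z$ affinely onto a thin strip of full width around $z'$. We call this a \emph{branch}. It has a fixed point in the interior of $R$. Taking $\gamma=1$, we see that \emph{the periodic points of $f$ are dense in $P$}.

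Now choose small, pairwise disjoint, closed discs $D_s$ about the singular points, and rectangles $R_s\subset\operatorname{int}D_s$ with a corner at $s$, both $\Gamma$-equivariantly. Take $\gamma=\gamma_s$ above. The square of a branch has positive diagonal derivative. There are four $\Gamma$-orbits of singular points. So after replacing $f$ by a power, with expansion factor $\lambda$, each map $\gamma_s^{-1}f$ has two disjoint branches on $R_s$, chosen equivariantly:
\[
(x,y)\mapsto(\lambda x,y/\lambda),\qquad (x,y)\mapsto w+\big(\lambda(x-w_1),(y-w_2)/\lambda\big).
\]
Here $s=(0,0)$, and $w=(w_1,w_2)$ has $w_1,w_2>0$. Let $\Lambda_s\ni s$ be the Cantor set of points whose whole orbit under these two branches is defined. Then $f(\Lambda_s)=\Lambda_{f(s)}$. The points of period two in $\Lambda_s$ are
\[
u=\frac{(w_1,\lambda w_2)}{1+\lambda},\qquad u'=\frac{(\lambda w_1,w_2)}{1+\lambda}.
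\]
Let $Q_s$ be the parallelogram with vertices $s,u,w,u'$. Call $[s,u]$ and $[w,u']$ its \emph{steep} sides, and $[s,u']$ and $[w,u]$ its \emph{shallow} sides. From the formulas we see that:
\begin{equation}\label{eq:sides}
\begin{gathered}
\text{$f$ maps the steep sides of $Q_s$ onto the shallow sides of $Q_{f(s)}$,}\\
\text{and along them it takes the outside of $Q_s$ to the inside of $Q_{f(s)}$.}
\end{gathered}
\end{equation}

\subsection{Quotients of Arbitrary Topological Type}
We use the following result of Biringer et al.\ \cite[Proposition~1.1]{Bi}, which for closed base surfaces is due to Goldman: \emph{an orientable surface with non-abelian fundamental group is covered by every open orientable surface.}

\begin{prop}\label{prop:quotient}
Every open orientable surface is homeomorphic to a quotient $X$ of $P$ by a torsion-free subgroup of $\Gamma$ with the following properties. We keep the notation $f,D_s,\Lambda_s,Q_s$ on $X$.
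\begin{enumerate}
\item There are $v,C>0$ with $d(z,f^nz)\ge v|n|-C$ for all $z\in\bigcup_s\Lambda_s$ and $n\in\Z$.
\item For each singular $s$, the points $f^n(s)$ converge to one and the same end $e(s)$ as $n\to+\infty$ and as $n\to-\infty$.
\item If singular points $s_j$ converge to an end $e$, then $e(s_j)\to e$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Pi$ be a component of the complement of the horizontal lines, and let $\Gamma_0$ be its stabilizer in $\ker\tau$. The quotient $\Pi/\Gamma_0$ is the strip $\R\times(-\frac12,\frac12)$ with a point of order two at each lattice point. So $\Gamma_0$ is a free product of infinitely many groups of order two, and it has a non-abelian torsion-free subgroup of index two. By the result just quoted, the given surface is $X=P/\Gamma_1$ for a torsion-free $\Gamma_1\le\Gamma_0$.

As $\Gamma_1\le\ker\tau$, there is a $1$-Lipschitz map from $X$ to the $\Z^2$-cover of the flat torus. Since $\tau(\gamma_s)\ne0$, this gives (1).

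The components of $P\setminus\Pi$ form a locally finite family of closed half-planes. The group $\Gamma_0$ permutes them freely, since $\tau$ is injective on the stabilizers of horizontal lines. They therefore project to a locally finite family of properly embedded closed half-planes in $X$, each of which converges to a single end. Each horizontal line lies in a component of $P\setminus\Pi$. By Lemma \ref{lem:drift}, each singular orbit thus stays within a uniform distance of one half-plane. This gives (2).

For (3), pass to a subsequence along which the half-planes attached to the $s_j$ are all equal or all distinct. In the first case $e(s_j)=e$. In the second case they are connected sets leaving every compact set, so they converge to $e$ together with $s_j$.
\end{proof}

\section{Removing the Singularities}\label{sec:remove}

Let $S$ be an open orientable surface with no punctures or infinitely many. Filling in all punctures, write $S=X\setminus\mc N$ with $\mc N$ closed and discrete. The hypothesis on $S$ implies that $X$ is open, and we give $X$ the structure of Proposition \ref{prop:quotient}.

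Let $\mc E$ be the space of ends of $X$. Let $\mc E_g$ be the closed set of non-planar ends, $\mc E_p$ the closed set of ends accumulated by $\mc N$, and $\mc E_c=\mc E\setminus(\mc E_g\cup\mc E_p)$. The open set $\mc E_c$ has no isolated points, as such a point would be an unfilled puncture of $S$. Fix $o\in X$ and put $b(z)=d(o,z)$.

\subsection{The Deleted Set}
Let $Z\subset X$ be the union of the following sets:
\begin{enumerate}
\item[(a)] the singular points $s$ with $e(s)\in\mc E_p$;
\item[(b)] the Cantor sets $\Lambda_s$ with $e(s)\in\mc E_c$;
\item[(c)] the four vertices of each $Q_s$ with $e(s)\in\mc E_g\setminus\mc E_p$;
\item[(d)] if $\mc E_p\neq\varnothing$, the orbits of the points $z_j$ chosen next.
\end{enumerate}
Take a dense sequence $(e_j)_{j\ge1}$ in $\mc E_p$ and unit speed minimizing rays $c_j$ from $o$ to $e_j$. By \eqref{eq:follow} there are points $z_j$ such that $f^n(z_j)$ is within a uniform distance of $c_j(j+|n|)$ for all $n\in\Z$.

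The set $Z$ is closed and invariant, and contains all singular points. By Proposition \ref{prop:quotient}(3) and the choice of the $z_j$, the points of types (a) and (d) form a closed discrete set that accumulates exactly on $\mc E_p$. They are distinct from the points of types (b) and (c), whose orbits tend to other ends. Decreasing $v$ if necessary, we have
\begin{equation}\label{eq:escape}
b(f^nz)\ge v|n|-b(z)-C\qquad\text{for all } z\in Z,\ n\in\Z.
\end{equation}

\subsection{Surgery along a Singular Orbit}\label{sec:surgery}
Simply deleting the points of type (c) would create unwanted ends. For each $s$ as in (c), we delete the vertices of $Q_s$ and also slit $X$ along its two steep sides. Each slit has an \emph{inner lip}, bordering $Q_s$, and an \emph{outer lip}. Take a new copy $Q_s'$ of $Q_s$ without its vertices. Glue the outer lips to the steep sides of $Q'_s$ by the identity, and the inner lips to the shallow sides of $Q'_{f(s)}$ by $f$. We call the glued arcs \emph{seams}, and the resulting oriented surface $X'$. By \eqref{eq:sides}, the affine structure and the two foliations extend across the seams.

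Let $\pi\colon X'\to X$ be the identity on the slit surface and the tautological map on each $Q_s'$. On the inner lips there are two possible values, which differ by $f$, and we choose either. Define $F\colon X'\to X'$ on an open dense set by
\[
F(p)=\begin{cases}
\text{the point $\pi(p)\in Q_s$ of the slit surface}&\text{if }p\in Q_s',\\
\text{the copy of $f(p)$ in }Q_s'&\text{if $p\in X$, $f(p)\in Q_s$, $s$ as in (c)},\\
f(p)&\text{otherwise.}
\end{cases}
\]
This extends to an affine homeomorphism. It is a bijection between open dense sets, so we need only check three kinds of arcs, using \eqref{eq:sides}.
\begin{enumerate}
\item The two sides of an outer seam of $Q_s$ go to $Q'_{f(s)}$ along a shallow side and to $Q_s$ along an inner lip. These are glued by $f$.
\item The two sides of an inner seam go to the two sides of a shallow side of $Q_{f(s)}$, where $X$ was not cut.
\item The two sides of the $f$-preimage of a steep side go to the two sides of an outer seam.
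\end{enumerate}

Put $M=X'\setminus\pi^{-1}(Z)$. It is a smooth affine surface whose transition maps have diagonal linear parts, and $F$ is a diffeomorphism of $M$ preserving the two coordinate line fields $E^u$ and $E^s$. The map $\pi$ is finite-to-one and sends $F$-orbits into $f$-orbits, and $Z$ contains no periodic point. Hence \emph{the periodic points of $F$ are dense in $M$}.

\subsection{The Topological Type}

\begin{prop}\label{prop:type}
$M$ is homeomorphic, and hence diffeomorphic, to $S$.
\end{prop}

\begin{proof}
For a singular orbit $O$ of type (c), let $Y_O$ be the part of $X'$ over $\bigcup_{s\in O}D_s$. It is a connected surface with boundary circles $\partial D_s$, on which $\Z$ acts by shifting $s$ along $O$. The quotient is a compact surface minus finitely many interior points.

Each corner of $Q_s$ has one steep and one shallow side. So a path turning around a deleted vertex goes from an inner lip to an outer lip, then through a corner of $Q'_s$, and arrives at an inner lip of $Q_{f^{-1}(s)}$, after which the pattern repeats. Thus the loop around each puncture of the quotient has non-zero image in $\Z$. It follows that $Y_O$ is a two-ended surface with finitely many half-planes attached along lines that run from one end to the other. In particular $Y_O$ has one end.

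Let $K\subset X$ be a compact subsurface whose boundary avoids the discs $D_s$. By Proposition \ref{prop:quotient}(3), all but finitely many $s$ lie in the component of $X\setminus K$ determined by $e(s)$. For each of the finitely many orbits $O$ of type (c) that contain an exception, choose a compact subset of $Y_O$ that has connected complement and contains the exceptional boundary circles. Let $K'$ be the union of these sets with the part of $K$ outside the surgery discs. The components of $X'\setminus K'$ correspond bijectively to those of $X\setminus K$, and such sets $K'$ exhaust $X'$. So the space of ends of $X'$ is $\mc E$.

An end in $\mc E_g$ remains non-planar, since $X$ minus the discs embeds in $X'$. By Proposition \ref{prop:quotient}(3), any other end has a neighborhood in which no surgery took place. Surgery occurs only if the genus is already infinite, so the genus is unchanged.

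The space of ends of $M$ is therefore $\mc E\cup\mc N'\cup\bigcup_{e(s)\in\mc E_c}\Lambda_s$, where $\mc N'$ is discrete and accumulates exactly on $\mc E_p$. That of $S$ is $\mc E\cup\mc N$. Partition $\mc E_c$ into open Cantor sets $\mc E_i$, with diameters tending to zero if there are infinitely many. By Proposition \ref{prop:quotient}(3), the sets $\mc E_i\cup\bigcup_{e(s)\in\mc E_i}\Lambda_s$ are again open Cantor sets with diameters tending to zero. Map each homeomorphically to $\mc E_i$. As $\mc N'$ and $\mc N$ have the same accumulation set, a back-and-forth choice gives a bijection between them that extends continuously by the identity of $\mc E_p$.

Together with the identity of $\mc E_g\cup\mc E_p$, these maps form a homeomorphism between the spaces of ends of $M$ and $S$ that matches the non-planar ends. Two orientable surfaces of the same genus admitting such a homeomorphism are homeomorphic \cite{Ri}.
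\end{proof}

\section{Construction of the Metric}\label{sec:metric}

We construct three successively larger norms $\|\cdot\|_0\le\|\cdot\|_1\le\|\cdot\|_2$ on $E^u$ and $E^s$, which are always declared orthogonal. In this section $C$ and $c$ denote positive constants that may change from line to line.

\subsection{The Flat Norm}
On each $Q_s'$ choose a continuous function $t$ with values in $[-1,0]$, equal to $0$ on the steep sides and to $-1$ on the shallow sides. Put $t=0$ on the slit surface. The norms $\lambda^{t}|dx|$ on $E^u$ and $\lambda^{-t}|dy|$ on $E^s$ agree across the seams, and define a continuous norm $\|\cdot\|_0$.

At $p$, the map $dF$ multiplies this norm by $\lambda^{r(p)}$ on $E^u$ and by $\lambda^{-r(p)}$ on $E^s$, where $r\colon M\to[0,1]$ is continuous. In the three cases of the definition of $F$, the value $r(p)$ is $-t(p)$, $1+t(Fp)$ and $1$. Write $r_n=\sum_{i=0}^{n-1}r\circ F^i$. Then $r_3\ge1$, and
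\begin{equation}\label{eq:time}
\pi(F^np)=f^k(\pi p)\quad\text{for some $k$ with }|k-r_n(p)|\le1.
\end{equation}

For $z\in X\setminus Z$, let $\ell(z)=\max\{0,-\log_\lambda d(z,Z)\}$. We regard $b$ and $\ell$ as functions on $M$ through $\pi$. The map $f$ is $\lambda$-bi-Lipschitz, preserves $Z$, and moves points by at most some $\Delta\ge1$. So $b$ and $\ell$ change by a bounded amount under $F$ and across a seam. Using a partition of unity, choose a continuous $h\ge0$ on $M$ with $|h-b-\ell|\le C$. Then $h$ is proper and $|h\circ F-h|\le C$.

Let $\Hol_\sigma$ denote parallel transport along a path $\sigma$ for the affine structure. It preserves $E^u$ and $E^s$, and commutes with $dF$. A \emph{leaf arc} is a stable or unstable segment.

\begin{lemma}\label{lem:short}
There is $\epsilon_0>0$ such that every straight segment in $M$ of $\|\cdot\|_0$-length at most $\epsilon_0$ is embedded and crosses a bounded number of seams. Consequently:
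\begin{enumerate}
\item along a leaf arc $\sigma$ of $\|\cdot\|_0$-length at most $1$, the function $b$ varies by at most $C$, and $\|\Hol_\sigma\|_0\le C$;
\item along a leaf arc through $q$ of $\|\cdot\|_0$-length at most $c\lambda^{-\ell(q)}$, the function $\ell$ varies by at most $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
There are finitely many shapes of parallelograms. So away from the deleted vertices, $X'$ is covered by charts of uniform size, each either a disc meeting at most one seam or a cone of angle at least $\pi$. Near a deleted vertex, $X'$ is an infinite chain of sectors, every second one of which has angle at least $\pi$. A straight segment missing the apex of a cone or chain is either radial, or has strictly monotone angular coordinate and turns through less than a half-plane. This proves the first assertion. The others follow because $t$ is bounded, $b$ and $d(\pi(\cdot),Z)$ are uniformly Lipschitz between seams, and $b,\ell$ have bounded jumps.
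\end{proof}

\subsection{Making the Leaves Complete}
For constants $0<\theta<1\le L$, define
\[
\varphi^+(p)=\min_{n\ge0}\big(\theta r_n(p)+Lh(F^np)\big),\qquad
\varphi^-(p)=\min_{n\ge0}\big(\theta r_n(F^{-n}p)+Lh(F^{-n}p)\big).
\]
Locally only finitely many $n$ matter, so these functions are continuous. They satisfy $0\le\varphi^\pm\le Lh$ and
\[
-\theta r\le\varphi^+\circ F-\varphi^+\le C,\qquad -C\le\varphi^-\circ F-\varphi^-\le\theta r.
\]
Let $\|\cdot\|_1$ be $\lambda^{\varphi^+}\|\cdot\|_0$ on $E^u$ and $\lambda^{\varphi^-}\|\cdot\|_0$ on $E^s$. With $\mu=\lambda^{1-\theta}>1$ we obtain
\begin{equation}\label{eq:hyp}
\mu\le\|dF^3|_{E^u}\|_1\le C,\qquad \mu\le\|dF^{-3}|_{E^s}\|_1\le C
\end{equation}
at every point. The next lemma is where the drift of $Z$ is used.

\begin{lemma}\label{lem:weights}
One can choose $\theta$, $L$ and $K_0$ so that $\varphi^\pm\ge cb-C$ everywhere, and $\varphi^\pm\ge(1+c)\ell-C$ wherever $\ell\ge K_0(b+1)$.
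\end{lemma}

\begin{proof}
We treat $\varphi^+$, the other case being symmetric. By \eqref{eq:time} we have $h(F^np)\ge b(p)-\Delta r_n(p)-C$, which gives $\varphi^+\ge(\theta/\Delta)b-C$.

Suppose that $\ell=\ell(p)\ge K_0(b(p)+1)$, and let $z\in Z$ be at distance $\lambda^{-\ell}$ from $\pi p$. For $k\le\ell/2$ we have $\ell(f^k\pi p)\ge\ell/2$. For $\ell/2\le k\le\ell$ the point $f^k\pi p$ is within distance $1$ of $f^kz$. If $K_0$ is large, \eqref{eq:escape} then gives
\[
b(f^k\pi p)\ge v\ell/2-b(p)-C\ge v\ell/4.
\]
Put $\kappa=v/(8\Delta)$. For $\ell\le k\le(1+\kappa)\ell$ we still have $b(f^k\pi p)\ge v\ell/8-C$. So there is $c_0>0$, independent of $\theta$ and $L$, such that for every $n$
\[
r_n(p)\ge(1+\kappa)\ell-1\qquad\text{or}\qquad h(F^np)\ge c_0\ell-C.
\]
It remains to choose $\theta<1$ with $\theta(1+\kappa)>1$, and $L\ge2/c_0$.
\end{proof}

\begin{lemma}\label{lem:long}
If $\sigma$ is a leaf arc from $p$ to $q$ of $\|\cdot\|_1$-length $|\sigma|$, then
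\[
h(q)\le C\big(1+h(p)+\log(1+|\sigma|)\big).
\]
In particular all leaves are complete for $\|\cdot\|_1$. Moreover there is $k\ge1$ such that
\begin{equation}\label{eq:poly}
\|\Hol_\sigma\|_1\le C\lambda^{Ch(p)}(1+|\sigma|)^{k-1}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $K_1$ much larger than $K_0$. Suppose first that $\ell(q)\le K_1(b(q)+1)$, so that $h(q)\le C(b(q)+1)$. If $\sigma$ has $\|\cdot\|_0$-length at most $1$, then $b(q)\le b(p)+C$. Otherwise Lemmas \ref{lem:short} and \ref{lem:weights}, applied to the final subarc of $\|\cdot\|_0$-length $1$, give $|\sigma|\ge\lambda^{cb(q)-C}$.

Suppose next that $\ell(q)>K_1(b(q)+1)$, so that $h(q)\le2\ell(q)+C$. If $\sigma$ has $\|\cdot\|_0$-length at most $c\lambda^{-\ell(q)}$, then $\ell(q)\le\ell(p)+C$. Otherwise $\ell\ge K_0(b+1)$ on the final subarc of that length, and Lemma \ref{lem:weights} gives $|\sigma|\ge\lambda^{c\ell(q)-C}$. This proves the first inequality. As $h$ is proper, a leaf ray of finite length stays in a compact set, so the leaves are complete.

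For some $n$ with $|n|\le C\log(2+|\sigma|)$, the arc $F^n\sigma$ has $\|\cdot\|_0$-length at most $1$. Lemma \ref{lem:short} then gives $\|\Hol_\sigma\|_0\le C\lambda^{2|n|}$. Since $\|\cdot\|_0\le\|\cdot\|_1\le\lambda^{Lh}\|\cdot\|_0$, the bound \eqref{eq:poly} follows from the first inequality.
\end{proof}

\subsection{Uniform Local Product Structure}
For $\xi\in E^u_p$ define
\[
\|\xi\|_2=\sup_\sigma\frac{\|\Hol_\sigma\xi\|_1}{(1+|\sigma|)^{k}},
\]
where $\sigma$ runs over the stable arcs starting at $p$, including the trivial one. On $E^s$ use the same formula with unstable arcs. By \eqref{eq:poly} the quotient tends to zero as $|\sigma|\to\infty$, locally uniformly in $p$. So $\|\cdot\|_2$ is finite and continuous. It has three further properties.
\begin{enumerate}
\item[(i)] It dominates $\|\cdot\|_1$, so the leaves remain complete.
\item[(ii)] It satisfies \eqref{eq:hyp} with the same $\mu$ and a larger $C$. Indeed, $F^3$ maps the stable arcs from $p$ bijectively to those from $F^3p$, and $|\sigma|/C\le|F^3\sigma|\le|\sigma|$. The same applies to $F^{-3}$ and unstable arcs.
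\item[(iii)] For $\xi\in E^u$ and $\sigma$ stable, or the reverse, $\|\Hol_\sigma\xi\|_2\le(1+|\sigma|)^k\|\xi\|_2$. This follows from $1+a+a'\le(1+a)(1+a')$.
\end{enumerate}

In an affine chart write the norms as $U|dx|$ and $V|dy|$. By (i) and (iii), $\log U$ is $k$-Lipschitz along stable leaves and $\log V$ is $k$-Lipschitz along unstable leaves. Mollify these logarithms in a locally finite family of affine charts, at sufficiently small scales, and patch by a partition of unity. This changes the norms by a factor arbitrarily close to $1$, and the Lipschitz constants by at most $1$. We obtain a smooth metric $g$ with complete leaves. Its local unit fields $e_u=U^{-1}\partial_x$ and $e_s=V^{-1}\partial_y$ have bounded bracket
\[
[e_u,e_s]=(e_s\log U)\,e_u-(e_u\log V)\,e_s .
\]
After replacing $F$ by a power, there is a constant $N_0$ such that
\begin{equation}\label{eq:rates}
20\le\|dF|_{E^u}\|_g\le N_0,\qquad 20\le\|dF^{-1}|_{E^s}\|_g\le N_0 .
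\end{equation}

\begin{prop}\label{prop:charts}
For every $\eta>0$ there is $\epsilon>0$ such that each $p\in M$ is the center of a smooth embedding $\Psi_p\colon(-\epsilon,\epsilon)^2\to M$ whose coordinate vector fields are within $\eta$ of $e_u$ and $e_s$. In particular $g$ is complete.
\end{prop}

\begin{proof}
Define $\Psi_p(a,a')$ by following $e_u$ from $p$ for time $a$, and then $e_s$ for time $a'$. This is possible because the leaves are complete. The second coordinate field is $e_s$. The components of the first in the frame $(e_u,e_s)$ solve a linear differential equation in $a'$ with bounded coefficients and initial value $(1,0)$. So on $(-3\epsilon,3\epsilon)^2$ the first field is within $C\epsilon$ of $e_u$, and $\Psi_p$ is an immersion.

The foliations pull back to foliations that are nearly parallel to the axes. Hence two distinct points of $(-\epsilon,\epsilon)^2$ are opposite corners of a possibly degenerate product rectangle in the larger square. In the pulled back affine structure this is a Euclidean rectangle. Its diagonal is monotone with respect to both foliations, so it maps to a straight segment of $g$-length, and thus of $\|\cdot\|_0$-length, at most $C\epsilon$. For small $\epsilon$ this segment is embedded by Lemma \ref{lem:short}. So the two points have distinct images. Finally, all balls of radius $\epsilon/2$ are relatively compact, which gives completeness.
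\end{proof}

\section{Smoothing and Proof of the Main Theorem}\label{sec:end}

At this point $F$ is a complete Anosov diffeomorphism with bounded derivative, but its derivative need not be uniformly continuous. We correct this by a conjugacy.

\begin{prop}\label{prop:smooth}
$F$ is topologically conjugate to a $C^\infty$ uniform Anosov diffeomorphism of $M$.
\end{prop}

\begin{proof}
Let $\eta>0$ be small in terms of $N_0$. Rescale $g$ so that the charts of Proposition \ref{prop:charts} contain coordinate discs of radius $10$, and keep the discs centered on a maximal $1$-separated set. Color them with a number of colors independent of $\eta$, so that discs of one color are disjoint. The derivatives of the transition maps are locally within $O(\eta)$ of constant matrices $\operatorname{diag}(\pm1,\pm1)$.

We use one operation repeatedly. Given a $C^1$ map with bounded derivative, written in coordinates, replace it by its mollification at a scale $\delta\le\eta$ on a slightly smaller domain, and interpolate by a cutoff function. The new map is within $O(\delta)$ of the old one. Its derivative is within $O(\delta)$ of the convex hull of nearby values of the old derivative. On the smaller domain, its derivatives of every order are bounded in terms of $\delta$. The same is true wherever such bounds held before.

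\emph{The atlas.} Treat the colors in order, shrinking the discs slightly at each step, and never below radius $5$. Suppose that the transition maps among the earlier colors have uniformly bounded derivatives of every order. Apply the operation to the coordinate map of each disc of the next color, in each of the boundedly many earlier charts that it meets. Its derivative changes by $O(\eta)$, so it remains a coordinate map, and its transitions to the earlier charts now have uniform bounds. At the end we have an atlas with uniform bounds of all orders, whose coordinate fields are within $O(\eta)$ of $e_u$ and $e_s$. Patching the Euclidean metrics of these charts gives a metric of bounded geometry that is bi-Lipschitz to $g$.

\emph{The map.} By \eqref{eq:rates}, in the new charts $dF$ lies locally within $O(N_0\eta)$ of one of the four convex sets
\[
\{\operatorname{diag}(\pm a,\pm a'):\ 20\le a\le N_0,\ N_0^{-1}\le a'\le\tfrac1{20}\}.
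\]
Apply the operation to $F$, one color at a time, at a much smaller scale $\delta$. We get a map $\widehat F$, within $O(\delta)$ of $F$, with bounded derivatives of every order and with first derivative still within $O(N_0\eta)$ of these sets. For small $\eta$ this derivative has bounded inverse. Thus $\widehat F$ is a local diffeomorphism properly homotopic to $F$, and hence a diffeomorphism. It uniformly preserves and expands the horizontal cones, and its inverse does the same for the vertical cones. The cone criterion and the stable manifold theorem \cite[Section~6.2]{KH} apply in these charts with uniform constants. They show that $\widehat F$ is a uniform Anosov diffeomorphism. In particular the splitting is uniformly continuous, being a uniform limit of uniformly continuous line fields.

\emph{The conjugacy.} For both $F$ and $\widehat F$, throughout charts of a fixed size, the upper left entry of the derivative has modulus at least $10$ and the other entries have modulus at most $\frac1{10}$. Along a pseudo-orbit, solve the orbit equation backward in the first coordinate and forward in the second. By these bounds this is a contraction on a ball of sequences in the supremum norm, with radius and contraction rate independent of $\delta$. So for small $\delta$, each orbit of either map is $O(\delta)$-shadowed by an orbit of the other, which is unique in that ball. By uniqueness, the two shadowing maps are continuous, are inverse to each other, and conjugate $F$ to $\widehat F$.
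\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Clearly (2) implies (1). Assume (1). If $S$ is closed, it has a line field and so is the torus. If $S$ is open and its set of punctures is finite and non-empty, then every puncture is periodic, contrary to Theorem \ref{thm:UY}. This gives (3).

Assume (3). On the torus take a hyperbolic automorphism. Otherwise Propositions \ref{prop:type} and \ref{prop:smooth} give a smooth uniform Anosov diffeomorphism $\widehat F$ of $S$, and its periodic points are dense because those of $F$ are. The unstable manifold of every periodic point is then dense \cite[Lemma~2.1]{UY}. A non-empty open set $V$ contains a periodic point $p$, say of period $n$. For each $0\le j<n$, the sets $\widehat F^{\,j+in}(V)$ contain arcs that exhaust $W^u(\widehat F^{\,j}p)$ as $i\to\infty$. So they meet any given non-empty open set for all large $i$, and $\widehat F$ is topologically mixing.
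\end{proof}

\begin{remark}\label{rem:margulis}
For $S=\R^2\setminus\Z^2$ we may take $X=P$ and let $Z$ be the singular set. Flat length along unstable leaves, carried over by the conjugacy, is then a system of Margulis measures in the sense of \cite[Theorem~1.5]{BD}. No unstable segment joins two singular points, since its backward iterates would be arbitrarily short. So every unstable leaf has infinite mass, although the half-leaves that end at a puncture have finite mass. The hypothesis of infinite mass in the compactness criterion \cite[Theorem~1.6]{BD} must therefore be imposed on half-leaves, which is how the proof of that criterion uses it.
\end{remark}

\end{document}
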